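\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\en}{\mathsf{e}}

\begin{document}
\title{\bf Soliton resolution and dominance of slow solutions for radial Klein--Gordon equations with arbitrarily weak damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial solutions of the focusing Klein--Gordon equation with a damping coefficient $\gamma(t)$ that decreases to zero. For every energy-subcritical power in dimensions $3$ to $6$, and every such $\gamma$ with $\int^\infty\gamma=\infty$, we prove that each solution either blows up in finite time or converges to a stationary state. The divergence of the integral is necessary. Earlier results required $\gamma\sim t^{-a}$ with $a<1/2$. Outside a countable union of finite-dimensional sets of data, the energy of a global solution approaches its limit exactly at the rate $\exp(-\int^t\gamma)$. The proof rests on a rigidity theorem: at the energy level of a nondegenerate stationary state, ground or excited, a solution cannot leave that state without emitting energy at a positive speed. For the undamped equation this gives a one-pass theorem for all radial excited states. For short-range powers it also shows that soliton resolution along one sequence of times implies soliton resolution for all times.
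\end{abstract}

\section{Introduction}

Let $2\le d\le 6$, and let $f$ be a focusing, energy-subcritical nonlinearity, the model being
\begin{equation}\label{power}
f(u)=|u|^{p-1}u,\qquad p>1,\quad (d-2)p<d+2.
\end{equation}
We study real radial solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{l}
u_{tt}+\gamma(t)u_t-\Delta u+u=f(u),\quad t\ge t_0,\ x\in\R^d,\\[0.15cm]
(u(t_0),u_t(t_0))\in H^1(\R^d)\times L^2(\R^d),
\end{array}\right.
\end{equation}
where the damping coefficient satisfies
\begin{equation}\label{gamma}
\gamma\in C^1,\quad \gamma>0,\quad \gamma'\le0,\quad \gamma(t)\to0,\quad \Gamma(t):=\int_{t_0}^t\gamma(\tau)\,d\tau\to\infty .
\end{equation}
This allows $\gamma=\alpha/t$ with any $\alpha>0$, and still weaker dampings such as $1/(t\ln t)$.

When the source term is absent or defocusing, the expected decay rate of the energy is $e^{-\Gamma(t)}$. For the linear wave equation with weak damping this goes back to Wirth \cite{WIR}. Luo and Xiao \cite{LX} recently treated $u''+Au+\frac{\alpha}{t}u'+\nabla F(u)=0$ with a nonnegative superquadratic potential $F$. For coercive $A$ they showed that every nonzero solution is \emph{slow}, meaning that its energy is comparable to $t^{-\alpha}$. Equation \eqref{eq} has this form with $A=1-\Delta$, but the potential has the opposite sign. In the model case there are then infinitely many stationary states, and the first question is whether a global solution converges at all.

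When $\gamma\equiv0$, the corresponding question is the soliton resolution conjecture: a global radial solution should split into a stationary state and a free wave. The analogous statement is known for the radial energy-critical wave equation \cite{DKM,JL}. For the Klein--Gordon equation it is open (see \cite{ISH} for a recent account). Nakanishi and Schlag \cite{NS} settled the cubic case in $\R^3$ for energies up to slightly above that of the ground state. Their main tool is a \emph{one-pass theorem}, whose proof uses the variational characterization of the ground state.

When $\gamma$ is a positive constant, Burq, Raugel and Schlag \cite{BRS1} proved that each global radial solution converges to a stationary state; see \cite{CMY} for $d=1$ without symmetry. In \cite{BRS2} they turned to vanishing damping and singled out \eqref{gamma} as the minimal assumption. Under \eqref{gamma} they obtained convergence along a sequence of times. They proved full convergence for
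$$
\gamma(t)=2(1+t)^{-a}\quad\mbox{with}\quad
\left\{\begin{array}{ll}
a<1/3&\mbox{in general},\\
a<1/2&\mbox{if the stationary states are isolated}.
\end{array}\right.
$$

For very weak damping a new obstacle appears. An excursion away from a stationary state at time $t$ costs an amount of energy of order $\gamma(t)$ only. The available excess energy is of order $e^{-\Gamma(t)}$, which is far larger if $\gamma=\alpha/t$ with $\alpha<1$. So the energy balance does not prevent a solution from following a homoclinic loop of the undamped equation infinitely often. In finite dimensions, the general result of \cite{CEG} for nonconvex potentials and such dampings likewise concerns only Ces\`aro averages.

Our first result covers the whole range \eqref{gamma}. \emph{For \eqref{power} with $3\le d\le6$, every radial solution of \eqref{eq} either blows up in finite time or converges in $H^1\times L^2$ to a stationary state $Q$} (Theorem \ref{main} and Corollary \ref{cor}). No bound on the solution is assumed, and the statement fails for every integrable $\gamma$. The theorem holds for general $f$ whose radial stationary states are nondegenerate. For \eqref{power}, nondegeneracy is supplied by Tang's work on bound states \cite{TANG}.

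Second, slow solutions remain dominant. Unless the initial data lie in a countable union of finite-dimensional sets, $e^{\Gamma(t)}$ times the excess energy over $Q$ has a finite positive limit (Theorem \ref{rate}).

Third, the method applies to the undamped equation. We prove a one-pass theorem for every nondegenerate radial state, so that there are no homoclinic or heteroclinic orbits (Theorem \ref{onepass}). For short-range nonlinearities, including $u^3$ in $\R^3$, we show that soliton resolution along one sequence of times implies it for all times (Theorem \ref{seq}). For the energy-critical wave equation, the corresponding step is the no-return argument of Jendrej and Lawrie \cite{JL}.

The convergence and one-pass results come from one rigidity statement, Theorem \ref{rigid}. A solution that leaves $Q$ does so, in the limit, like $Q+e^{\lambda t}\phi$, where $\phi$ is an eigenfunction of the linearized operator. Suppose that it emits no energy at a positive speed. We show in turn that it decays in every cone $|x|>ct$ faster than any power, that it decays there exponentially, and that $\phi$ decays faster than any exponential. The last conclusion is impossible. After the departure, the argument uses the solution only for large $|x|$. For this reason we never have to exclude breathers, or concentration at the origin.

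Several ingredients have a history. Convex space-time weights are standard in scattering theory \cite{GRAF}, and the use of monotonicity to localize non-dispersive solutions is due to Martel and Merle \cite{MM}. Using Duhamel's formula forwards for some frequencies and backwards for the others is a device found, for example, in \cite{TAO}. Division on the complex characteristic variety comes from Rellich-type theorems \cite{HOR}. The principle that a non-radiating Klein--Gordon field is spectrally rigid was exploited in \cite{KK}.

Section 2 contains the assumptions and some standard facts. Section 3 is devoted to the rigidity theorem, and Section 4 to the convergence theorems and decay rates. Two lemmas used in Section 3 are proved in Section 5.

\section{Basic assumptions and wellposedness}

Let $\cH$ be the radial subspace of $H^1(\R^d)\times L^2(\R^d)$. We write $\vec u=(u,u_t)$ and
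$$
\|\vec u\|_{>R}^2=\int_{|x|>R}\left(u_t^2+|\nabla u|^2+u^2\right)dx,\qquad \|\vec u\|=\|\vec u\|_{>0}.
$$
The norm and scalar product of $L^2$ are $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$. We put $P=\partial_t^2-\Delta+1$, $F(y)=\int_0^yf$ and $t_+=\max\{t,0\}$.

\medskip
\textbf{Assumption (H1).} $f\in C^1(\R)$, $f(0)=f'(0)=0$, and
$$
|f'(y)-f'(z)|\le C|y-z|^{\nu}(1+|y|+|z|)^{p-1-\nu},
$$
where $p>1$, $(d-2)p<d+2$ and $0<\nu\le\min\{1,p-1\}$.

\medskip
\textbf{Assumption (H2).} There is $s>2$ such that $sF(y)\le yf(y)$ for all $y\in\R$.

\medskip
Both assumptions are in force throughout. The coefficient $\gamma$ either satisfies \eqref{gamma} or vanishes identically. For an interval $I$, let $Y_q(I)=L^q(I;L^{2q})$ and
$$
\|u\|_{Y(I)}=\sup_I\|\vec u\|+\|u\|_{Y_{1+\nu}(I)}+\|u\|_{Y_p(I)}.
$$
By (H1) and H\"older's inequality,
\begin{equation}\label{flip}
\|f(u)-f(v)\|_{L^1(I;L^2)}\le C\sum_{q\in\{1+\nu,\,p\}}\left(\|u\|_{Y_q}+\|v\|_{Y_q}\right)^{q-1}\|u-v\|_{Y_q}.
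\end{equation}
Strichartz estimates and a contraction argument then give the following standard result (cf.\ \cite[Section 2.1]{BRS2}). The restriction $d\le6$ comes only from these estimates.

\begin{proposition}\label{wp}
For each $M>0$ there are $\tau_M\in(0,1]$ and $C>0$ with the following properties. Data of norm at most $M$, given at any time $t_1\ge t_0$, generate a unique solution with $\vec u\in C(I;\cH)$ and $\|u\|_{Y(I)}<\infty$, where $I=[t_1-\tau_M,t_1+\tau_M]\cap[t_0,\infty)$. Two such solutions satisfy
$$
\|u-v\|_{Y(I)}\le C\|\vec u(t_1)-\vec v(t_1)\|.
$$
If the equation for $v$ has an additional source $g$ with $\|g\|_{L^1(I;L^2)}\le1$, the same holds with $C\|g\|_{L^1(I;L^2)}$ added on the right. A solution with a finite maximal time blows up in $\cH$. The energy $E(\vec u)=\frac12\|\vec u\|^2-\int F(u)\,dx$ satisfies
$$
\frac{d}{dt}E(\vec u(t))=-\gamma(t)\|u_t(t)\|_2^2 .
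$$
\end{proposition}

We use Strauss's inequality \cite{STR} for radial functions,
\begin{equation}\label{strauss}
|u(x)|\le C|x|^{-(d-1)/2}\|u\|_{H^1(\{y:\,|y|>|x|\})},
\end{equation}
and the compactness of the embedding of radial $H^1$ functions into $L^{2+\nu}\cap L^{p+1}$. We also use the exterior energy inequality: if $Pw+\gamma w_t=G$ with $\gamma\ge0$, then for $t\ge t'$
\begin{equation}\label{ext}
\|\vec w(t)\|_{>R+t-t'}\le\|\vec w(t')\|_{>R}+\int_{t'}^t\|G(\tau)\|_{L^2(|x|>R+\tau-t')}\,d\tau .
\end{equation}

A \emph{stationary state} is a radial solution $Q\in H^1$, possibly zero, of $-\Delta Q+Q=f(Q)$. We write $\vec Q=(Q,0)$. It is classical that $Q$ is bounded and that $Q$ and $\nabla Q$ decay exponentially. Fix $\varepsilon_0>0$ with $|Q|^\nu\le Ce^{-\varepsilon_0|x|}$. We call $Q$ \emph{nondegenerate} if
$$
L=-\Delta+1-f'(Q),
$$
acting on radial functions, has trivial kernel.

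\medskip
\textbf{Assumption (H3).} Every stationary state is nondegenerate.

\medskip
Assumption (H3) is used only where it is mentioned. For \eqref{power} it is discussed in Section 4.3.

Let $Q$ be nondegenerate. The essential spectrum of $L$ is $[1,\infty)$, so the projection $\Pi$ onto its negative spectral subspace has finite rank. Fix $k>0$ such that $-L\ge k^2$ on the range of $\Pi$. On $\ker\Pi$, the form $\langle Lw,w\rangle$ is equivalent to $\|w\|_{H^1}^2$. Put
$$
N(w)=f(Q+w)-f(Q)-f'(Q)w,\qquad \cE=E(\vec Q+\vec w)-E(\vec Q).
$$
Since $|N(w)|\le C(|w|^{1+\nu}+|w|^p)$, for small $\|\vec w\|$ we have
\begin{gather}
\|N(w)\|_{H^{-1}}\le C\|\vec w\|^{1+\nu},\qquad
\cE=\tfrac12\|w_t\|_2^2+\tfrac12\langle Lw,w\rangle+O(\|\vec w\|^{2+\nu}),\label{expand}\\
\|\vec w\|^2\le C\left(\cE_++\|\Pi w\|_2^2\right).\label{coer}
\end{gather}

\section{Solutions leaving a stationary state}

Let $Q$ be nondegenerate and let $0<\rho\le\rho_Q$, where $\rho_Q$ is a small constant depending only on $Q$ and $f$. Consider functions $\vec u_n\in C([-S_n,T_n];\cH)$, with $S_n,T_n\to\infty$, such that
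$$
Pu_n=f(u_n)+g_n,\qquad f(u_n),\,g_n\in L^1([-S_n,T_n];L^2).
$$
We call $(u_n)$ a \emph{non-radiating departure} from $Q$ if the following conditions hold for some $M,R_0\ge1$.

\begin{itemize}
\item[(R1)] $\|\vec u_n(t)-\vec Q\|\le\rho$ for $t\le0$, with equality at $t=0$. Moreover, $\limsup_nE(\vec u_n(t))\le E(\vec Q)$ for each $t\le0$.
\item[(R2)] $\|\vec u_n(t)\|_{>R_0}\le M$ for all $n$ and $t$.
\item[(R3)] For all $T,c>0$, we have $g_n\to0$ in $L^1([-T,0];L^2)$ and in $L^1([0,T];L^2(|x|>R_0))$, and
$$
\int_0^{T_n}\|g_n(t)\|_{L^2(|x|>R_0+ct)}\,dt\to0 .
$$
\item[(R4)] $\|\vec u_n(T_n)\|_{>cT_n}\to0$ for every $c>0$.
\end{itemize}

Our aim is to show that no such sequence exists. In the four lemmas below we suppose that one is given. By \eqref{strauss} we may enlarge $R_0$ so that
\begin{equation}\label{small}
|u_n|\le1,\quad |Q|\le1,\quad |F(u_n)|\le\tfrac14u_n^2\qquad\mbox{for }|x|\ge R_0 .
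\end{equation}

Put $w_n=u_n-Q$. By (R1)--(R3), the equation and the Arzel\`a--Ascoli theorem, we may pass to a subsequence such that $\vec w_n(t)\rightharpoonup\vec W(t)$ for every $t$. The convergence is weak in $\cH$ if $t\le0$, and weak in $(H^1\times L^2)(|x|>R_0)$ if $t>0$. By Rellich's theorem,
$$
PW=f(Q+W)-f(Q)\quad\mbox{in }\{t<0\}\cup\{|x|>R_0\}.
$$
The first lemma describes the past of $W$.

\begin{lemma}\label{past}
There are $\lambda,\varepsilon>0$ and a radial $\phi\ne0$ with $L\phi=-\lambda^2\phi$ such that, for $t\le0$ and $R\ge0$,
\begin{align}
\|W(t)-e^{\lambda t}\phi\|_2&\le Ce^{(\lambda+\varepsilon)t},\label{asym}\\
\limsup_n\|\vec w_n(t)\|_{>R}&\le Ce^{\lambda(t-R)}.\label{tail}
\end{align}
\end{lemma}

\begin{proof}
Let $a=\Pi W$ and $z=\|a\|_2^2$. Since $\Pi$ has finite rank, (R1) and \eqref{coer} give
\begin{equation}\label{dom}
\|\vec W(t)\|\le\limsup_n\|\vec w_n(t)\|\le C\|a(t)\|_2,\qquad t\le0 .
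\end{equation}
In particular $a(0)\ne0$. From $a''+La=\Pi N(W)$, \eqref{expand} and \eqref{dom} we obtain
$$
z''\ge(2k^2-C\rho^\nu)z\ge k^2z,
$$
provided that $\rho_Q$ is small. As $z$ is bounded, it follows that $z(t)\le z(0)e^{kt}$. On the other hand, $\|a'\|_2\le C\|a\|_2$ by \eqref{dom}, so $\|a(t)\|_2\ge e^{Ct}\|a(0)\|_2$. Hence
$$
\lambda:=\sup\{\sigma:\ a(t)=O(e^{\sigma t})\mbox{ as }t\to-\infty\}\in(0,\infty).
$$

Let $-\lambda_j^2$, with $\lambda_j>0$, be the negative eigenvalues of $L$. Choose $\varepsilon\in(0,\nu\lambda)$ so that no $\lambda_j$ lies in $(\lambda,\lambda+\varepsilon]$. Then $\|N(W)\|_{H^{-1}}=O(e^{(\lambda+\varepsilon)t})$. The coordinates of $a$ in an eigenbasis are bounded and satisfy $a_j''-\lambda_j^2a_j=O(e^{(\lambda+\varepsilon)t})$. Therefore
$$
a_j=c_je^{\lambda_jt}+O(e^{(\lambda+\varepsilon)t}).
$$
By the definition of $\lambda$, we have $c_j=0$ if $\lambda_j<\lambda$, and $c_j\ne0$ for some $j$ with $\lambda_j=\lambda$. This defines $\phi$. On $\ker\Pi$ the operator $L^{-1/2}$ maps $H^{-1}$ into $L^2$, and
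$$
(1-\Pi)W(t)=\int_{-\infty}^tL^{-1/2}\sin\big((t-\tau)L^{1/2}\big)(1-\Pi)N(W(\tau))\,d\tau .
$$
This is $O(e^{(\lambda+\varepsilon)t})$ in $L^2$, which proves \eqref{asym}. Now \eqref{dom} gives \eqref{tail} for $R\le R_0$.

For $R>R_0$, apply \eqref{ext} to $w_n$, starting from the time $t'=t-(R-R_0)$ and the radius $R_0$. For $t'\le\tau\le t$ and $|x|>R_0+\tau-t'$, we have
$$
|f(u_n)-f(Q)|\le C\left(e^{-\varepsilon_0(\tau-t')}+\|\vec w_n(\tau)\|^\nu\right)|w_n| .
$$
By Fatou's lemma, the upper limit of the integral of the bracket over $[t',t]$ is bounded independently of $t$ and $R$. Gronwall's inequality and (R3) yield $\limsup_n\|\vec w_n(t)\|_{>R}\le Ce^{\lambda t'}$, which is \eqref{tail}.
\end{proof}

The second lemma turns the qualitative condition (R4) into rapid decay.

\begin{lemma}\label{poly}
For all $c,A>0$, we have $\|\vec W(t)\|_{>r}\le C_{c,A}\,r^{-A}$ whenever $t\ge0$ and $r\ge\max\{R_0,ct\}$.
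\end{lemma}

\begin{proof}
Write $u,g$ for $u_n,g_n$, and set
$$
\mathcal L=\tfrac12\left(u_t^2-|\nabla u|^2-u^2\right)+F(u),\qquad \en=u_t^2-\mathcal L,\qquad j=-u_t\nabla u .
$$
Thus $\en$ is the energy density. The equation gives
\begin{gather*}
\partial_t\en+\operatorname{div}j=gu_t,\qquad
\partial_tj+\operatorname{div}(\nabla u\otimes\nabla u)+\nabla\mathcal L=-g\nabla u,\\
\mathcal L=\tfrac14(\partial_t^2-\Delta)u^2-\left(\tfrac12uf(u)-F(u)\right)-\tfrac12gu .
\end{gather*}
Since $Pu\in L^1L^2$, these identities hold in distributions, by regularization. By \eqref{small}, for $|x|\ge R_0$ we have $|j|\le\en$, and $\en$ is comparable to $u_t^2+|\nabla u|^2+u^2$.

Fix $0<c<1/2$ and $R\ge R_0/c$. Constants may depend on $c$ but not on $R$. The symbol $o(1)$ refers to $n\to\infty$, uniformly in $t\in[0,T_n]$. Define
$$
m_n(c,R)=\sup_{0\le t\le T_n}\|\vec u_n(t)\|^2_{>c(t+R)},\qquad m(c,R)=\limsup_nm_n(c,R)\le M^2 .
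$$
Let $h$ be smooth and convex, zero on $[0,c]$, positive on $(c,\infty)$ and affine on $[1,\infty)$. Put
$$
\Phi(t,x)=(t+R)\,h\Big(\frac{|x|}{t+R}\Big),\qquad\Theta=(\partial_t^2-\Delta)\Phi .
$$
The function $\Phi$ is jointly convex in $(t,x)$ and is supported in $|x|\ge c(t+R)$. Its derivatives of order $i=1,2,3$ are $O((t+R)^{1-i})$. Let
$$
I_0=\int(\Phi_t\,\en+\nabla\Phi\cdot j)\,dx,\qquad I=I_0+\frac12\int\Theta uu_t\,dx .
$$
With $Z=(u_t,-\nabla u)$, the three identities above yield
\begin{align*}
I'=\int\Big[&D^2_{t,x}\Phi(Z,Z)+\tfrac12u(\Theta_tu_t-\nabla\Theta\cdot\nabla u)+\Theta\left(\tfrac12uf(u)-F(u)\right)\\
&+g\left(\Phi_tu_t-\nabla\Phi\cdot\nabla u+\tfrac12\Theta u\right)\Big]dx .
\end{align*}
The first term is nonnegative. Put $\beta=\min\{1,\nu(d-1)/2\}$. Using \eqref{strauss} in the third term, we get
$$
I'\ge-C(t+R)^{-1-\beta}m_n(c,R)-C\|g(t)\|_{L^2(|x|>R_0+ct)} .
$$
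By (R4), $I(T_n)=o(1)$. Also $|I-I_0|\le CR^{-1}m_n(c,R)$. Integrating from $t$ to $T_n$ and using (R3), we find
\begin{equation}\label{I0}
I_0(t)\le CR^{-\beta}m_n(c,R)+o(1).
\end{equation}
Next, since $|j|\le\en$, the energy identity outside a light cone gives
\begin{equation}\label{outer}
\|\vec u(t)\|^2_{>t+R}\le C\|\vec u(0)\|^2_{>R}+o(1).
\end{equation}

Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $K(t)=\int\chi\big(\frac{|x|}{t+R}\big)\Phi\,\en\,dx$. Then $K(0)\le CR\|\vec u(0)\|^2_{>cR}$ and
$$
K'\le I_0+C\|\vec u(t)\|^2_{>t+R}+C(t+R)\|g(t)\|_{L^2(|x|>R_0+ct)} .
$$
Integrating and using \eqref{I0}, \eqref{outer} and (R3), we obtain
$$
\frac{K(t)}{t+R}\le C\|\vec u(0)\|^2_{>cR}+CR^{-\beta}m_n(c,R)+o(1).
$$
The left side controls the energy in $2c(t+R)<|x|<t+R$, and \eqref{outer} controls the energy beyond. By \eqref{tail} and the decay of $Q$, there is therefore $\varepsilon'>0$ such that
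$$
m(2c,R)\le C_c\left(e^{-\varepsilon'cR}+R^{-\beta}m(c,R)\right).
$$
Iterating $i$ times, starting from $2^{-i}c$, we get $m(c,R)=O(R^{-i\beta})$ as $R\to\infty$, for every $i$.

Finally, if $r\ge2ct$ is large, then $r=c(t+R)$ with $R\ge r/(2c)$. By weak lower semicontinuity, $\|\vec W(t)\|_{>r}\le m(c,R)^{1/2}+\|\vec Q\|_{>r}$. Bounded values of $r$ are covered by (R2). As $c$ is arbitrarily small, the lemma follows.
\end{proof}

Let $\chi_0$ be a smooth radial function, equal to $0$ for $|x|\le R_0+1$ and to $1$ for $|x|\ge R_1:=R_0+2$. Define
$$
v=\chi_0W,\qquad G=Pv=\chi_0\big(f(Q+W)-f(Q)\big)-[\Delta,\chi_0]W
$$
on all of $\R^{1+d}$. Then $v$ is bounded, and Lemmas \ref{past} and \ref{poly} give
\begin{align}
&\|\vec v(t)\|+\|G(t)\|_2\le C\min\{1,e^{\lambda t}\},&&t\in\R,\label{V1}\\
&|G|\le C\big(e^{-\varepsilon_0|x|}+|v|^\nu\big)|v|,&&|x|>R_1,\label{V2}\\
&\|\vec v(t)\|_{>R}\le Ce^{\lambda(t-R)},&&t\le0,\ R\ge0,\label{V3}\\
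&\|\vec v(t)\|_{>R}\le C_{c,A}(1+R)^{-A},&&R\ge ct\ge0,\label{V4}
\end{align}
for all $c,A>0$. The next two lemmas use only these properties. Their proofs are given in Section 5.

\begin{lemma}\label{expo}
For every $b\in(0,1)$ there are $\varepsilon_1,C>0$ such that $|v(t,x)|\le Ce^{-\varepsilon_1(|x|-bt_+)}$ on $\R^{1+d}$.
\end{lemma}

\begin{lemma}\label{super}
For all $\kappa>0$ and $0<\sigma<\lambda$, we have $e^{\kappa|x|-\sigma t}v\in L^2(\R^{1+d})$.
\end{lemma}

We can now prove the rigidity theorem.

\begin{theorem}\label{rigid}
There is no non-radiating departure from a nondegenerate stationary state.
\end{theorem}

\begin{proof}
Suppose that there is one. Let $\kappa>0$, $R\ge R_1$ and $T=\kappa R/(2\lambda)$. By Lemma \ref{super}, there is $t\in[-T-1,-T]$ with $\|W(t)\|_{L^2(|x|>R)}\le C_\kappa e^{-\kappa R}$. Then \eqref{asym} gives
$$
\|\phi\|_{L^2(|x|>R)}\le C_\kappa e^{\lambda T-\kappa R}+Ce^{-\varepsilon T}=C_\kappa e^{-\kappa R/2}+Ce^{-\varepsilon\kappa R/(2\lambda)} .
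$$
Since $\kappa$ is arbitrary, the left side decays faster than every exponential in $R$.

However, $\phi$ is a nonzero solution of a linear second order ODE in $r=|x|$, whose coefficients are bounded for $r\ge1$. An interior estimate and Gronwall's inequality give, for $R\ge1$,
$$
\|\phi\|_{L^2(R<|x|<R+2)}\ge c\left(|\phi(R+1)|+|\phi'(R+1)|\right)\ge c'e^{-CR}
$$
with $c'>0$. This is a contradiction.
\end{proof}

\section{Convergence and decay rates}

To verify (R2) we need bounds that hold without any assumption on $\sup_t\|\vec u(t)\|$. The following lemma is based on the arguments of Levine \cite{LEV} and Cazenave \cite{CAZ}; see also \cite{BRS2}. Put $\mu=(s-2)/2$.

\begin{lemma}\label{apriori}
Let $u$ be a solution on an interval $I$ on which $\gamma\le\mu$.

\noindent (1) Let $I=[t_1,t_2]$, $\|\vec u(t_1)\|\le M_0$ and $\|u(t_2)\|_2\le M_0$. Then there are $M$ and $R_0$, depending only on $M_0$, $f$ and $d$, such that $\|\vec u(t)\|_{>R_0}\le M$ on $I$, and every subinterval of length $1$ contains a time at which $\|\vec u\|\le M$.

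\noindent (2) Let $I=[t_1,\infty)$. Then $E(\vec u)\ge0$ and $\|u\|_2$ is bounded. Hence the conclusions of (1) hold on $I$ for some $M$ and $R_0$.
\end{lemma}

\begin{proof}
Let $y=\|u\|_2^2$. By the equation and (H2),
\begin{equation}\label{y}
\begin{aligned}
y''&=2\|u_t\|_2^2-2\|u\|_{H^1}^2+2\int uf(u)\,dx-2\gamma\langle u,u_t\rangle\\
&\ge4\|u_t\|_2^2+\mu\|\vec u\|^2-2sE(\vec u).
\end{aligned}
\end{equation}
Since the energy does not increase, $2sE(\vec u)\le K$ on $I$, with $K>0$ depending only on a bound for $\|\vec u(t_1)\|$.

(1) From $y''\ge\mu y-K$ and the maximum principle, $y\le\max\{M_0^2,K/\mu\}$. Integrate \eqref{y} against a fixed nonnegative bump function supported in a unit subinterval, and move both derivatives onto the bump function. This shows that the subinterval contains a time at which $\|\vec u\|\le M_1$, where $M_1\ge M_0$ is a constant of the required kind.

Given $t\in I$, choose $t'\in[t-1,t]\cap I$ with $\|\vec u(t')\|\le M_1$. Let $R$ be large in terms of $M_1$. As long as $\|\vec u(\tau)\|_{>R+\tau-t'}\le2M_1$, inequality \eqref{strauss} gives $|f(u)|\le|u|/4$ in that region. Then \eqref{ext} improves the bound to $3M_1/2$ for $\tau\le t$. By continuity, $\|\vec u(t)\|_{>R+1}\le2M_1$.

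(2) It is impossible that $y'>0$ and $y''\ge(4+\mu)\|u_t\|_2^2$ on a half-line. Indeed, we would have $yy''\ge(1+\mu/4)(y')^2$, so $y^{-\mu/4}$ would be positive, concave and strictly decreasing there. By \eqref{y}, this situation would arise if $E(\vec u)<0$ at some time. It would also arise if $y>K/\mu$ and $y'>0$ at some time. Hence $E(\vec u)\ge0$ and $y\le\max\{y(t_1),K/\mu\}$.
\end{proof}

\subsection{Non-integrable damping}

Here we assume \eqref{gamma} and write $E(t)=E(\vec u(t))$. The next lemma is a version of \cite[Theorem 1.3]{BRS2} that also locates the times.

\begin{lemma}\label{return}
Let $u$ be a global solution. Let $J_n=[\alpha_n,\beta_n]$ satisfy $\alpha_n\to\infty$ and $\int_{J_n}\gamma=1$. Then, along a subsequence, there are $t_n\in J_n$ and a stationary state $Q$ such that $\vec u(t_n)\to\vec Q$ in $\cH$.
\end{lemma}

\begin{proof}
By Lemma \ref{apriori}, $E(t)$ has a finite limit $E_\infty$. Consider the intervals $I_i=[\alpha_n+2i-2,\alpha_n+2i]$ contained in $J_n$. Since $\gamma$ is nonincreasing,
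$$
\sum_i\gamma(\alpha_n+2i)\ge\tfrac12-\gamma(\alpha_n),\qquad
\sum_i\gamma(\alpha_n+2i)\int_{I_i}\|u_t\|_2^2\,dt\le E(\alpha_n)-E_\infty .
$$
So we can select one of them, for each large $n$, such that the integral of $\|u_t\|_2^2$ over it tends to $0$. Its first half contains a time $\tau_n$ with $\|\vec u(\tau_n)\|\le M$.

Put $u_n=u(\tau_n+\cdot)$. By Proposition \ref{wp}, $\vec u_n$ is bounded on $[0,\tau_M]$. Moreover $\partial_tu_n\to0$ in $L^2([0,\tau_M];L^2)$. Along a subsequence, $u_n(0)\rightharpoonup Q$ in $H^1$. Then $u_n(t)\rightharpoonup Q$ for each $t$, and $u_n\to Q$ in $C([0,\tau_M];L^{2+\nu}\cap L^{p+1})$. Passing to the limit in the equation shows that $Q$ is stationary.

Let $0\le\theta\in C_c^\infty(0,\tau_M)$ with $\int\theta=1$. Testing the equation with $\theta u_n$ gives
$$
\int\theta\|u_n\|_{H^1}^2\,dt\to\int Qf(Q)\,dx=\|Q\|_{H^1}^2 .
$$
Together with the weak convergence, this yields $\int\theta\|\vec u_n-\vec Q\|^2dt\to0$, and the lemma follows.
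\end{proof}

The first main theorem concerns convergence.

\begin{theorem}\label{main}
Assume (H1), (H2) and \eqref{gamma}, and let $u$ be a global radial solution of \eqref{eq}. Then $\vec u(t_n)\to\vec Q$ for some $t_n\to\infty$ and some stationary state $Q$. If $Q$ is nondegenerate, then
$$
\lim_{t\to\infty}\|\vec u(t)-\vec Q\|=0 .
$$
In particular, under (H3), every radial solution either blows up in finite time or converges to a stationary state.
\end{theorem}

\begin{proof}
The sequence $t_n$ is given by Lemma \ref{return}. It follows that $E(t)\downarrow E(\vec Q)$.

Suppose that $Q$ is nondegenerate and that $\vec u(t)$ does not converge to $\vec Q$. Then there is $\rho\in(0,\rho_Q]$ such that, for large $n$, there is a first time $t_n^*>t_n$ with $\|\vec u(t_n^*)-\vec Q\|=\rho$. Since $Q$ solves \eqref{eq}, Proposition \ref{wp} gives $S_n:=t_n^*-t_n\to\infty$.

Apply Lemma \ref{return} to the intervals $\{t:1\le\Gamma(t)-\Gamma(t_n^*)\le2\}$. Along a subsequence, we obtain times $t_n'$ in these intervals such that $\vec u(t_n')$ converges in $\cH$. Since $\gamma\to0$, we have $T_n:=t_n'-t_n^*\to\infty$. Put
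$$
u_n=u(t_n^*+\cdot),\qquad g_n=-(\gamma u_t)(t_n^*+\cdot).
$$
Condition (R1) holds by construction, (R2) by Lemma \ref{apriori}, and (R4) because $\vec u_n(T_n)$ converges strongly. On $[-S_n,0]$ we have $\|g_n\|_2\le\rho\gamma(t_n)\to0$. Finally, by the Cauchy--Schwarz inequality,
$$
\Big(\int_0^{T_n}\|g_n\|_2\,dt\Big)^2\le\int_{t_n^*}^{t_n'}\gamma\,dt\int_{t_n^*}^{t_n'}\gamma\|u_t\|_2^2\,dt\le2\big(E(t_n^*)-E(\vec Q)\big)\to0 .
$$
So (R3) holds as well, which contradicts Theorem \ref{rigid}.
\end{proof}

The second theorem gives the exact rate. It is a slow--fast alternative in the spirit of \cite{GGH}. The functional $H$ in its proof plays the role of the auxiliary energy in \cite[Section 3]{LX}.

\begin{theorem}\label{rate}
Assume \eqref{gamma}, and let $\vec u(t)\to\vec Q$ with $Q$ nondegenerate. Then exactly one of the following holds.

\noindent (1) The solution is slow: $e^{\Gamma(t)}\big(E(t)-E(\vec Q)\big)$ has a limit in $(0,\infty)$, and for large $t$
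$$
C^{-1}e^{-\Gamma(t)}\le\|\vec u(t)-\vec Q\|^2\le Ce^{-\Gamma(t)} .
$$

\noindent (2) The solution is fast: $\|\vec u(t)-\vec Q\|=O(e^{-kt/4})$.

The initial data of the fast solutions converging to $Q$ form a set of Hausdorff dimension at most $\operatorname{rank}\Pi$, the radial Morse index of $Q$.
\end{theorem}

\begin{proof}
The two cases exclude each other because $\Gamma(t)=o(t)$. Let $w=u-Q$ and $z=\|\Pi w\|_2^2$. Then $w_{tt}+\gamma w_t+Lw=N(w)$, and $\cE=E(t)-E(\vec Q)$ is nonnegative and nonincreasing. By \eqref{expand} and \eqref{coer}, for large $t$,
$$
z''\ge2k^2z-o(1)\|\vec w\|^2\ge k^2z-o(1)\cE,\qquad \cE'\ge-o(1)(\cE+z).
$$
The function $\zeta=z'+kz$ is bounded and satisfies $\zeta'-k\zeta\ge-o(1)\cE$. Integrating from $t$ to $\infty$ and using the monotonicity of $\cE$, we get
\begin{equation}\label{z}
z'\le-kz+o(1)\cE .
\end{equation}
Hence $(\cE-z)'\ge-\frac k2(\cE-z)$ for large $t$. So if $\cE-z$ is positive at some large time, it stays positive. This leaves two cases.

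\medskip
\noindent\textbf{Case I}: \emph{$\cE\le z$ for all large $t$.} By \eqref{z}, $z'\le-kz/2$. Then \eqref{coer} gives (2).

\medskip
\noindent\textbf{Case II}: \emph{$z<\cE$ for all large $t$.} Now $\|\vec w\|^2$ is comparable to $\cE>0$, and
$$
H:=\cE+\tfrac\gamma2\langle w,w_t\rangle=(1+o(1))\cE .
$$
The equation and \eqref{expand} give $H'=-\gamma H+\frac{\gamma'}2\langle w,w_t\rangle+O(\gamma\|\vec w\|^{2+\nu})$. Therefore
$$
(\ln H+\Gamma)'=O(|\gamma'|)+O(\gamma H^{\nu/2}).
$$
Since $H\to0$ and $\gamma'\in L^1$, we first obtain $H\le Ce^{-\Gamma/2}$. The right side is then integrable, and (1) follows.

\medskip
It remains to bound the dimension. Let $\rho$ be small and let $T$ be a large integer. Consider two fast solutions $Q+w_1$ and $Q+w_2$ with $\|\vec w_i(t)\|\le\rho$ for $t\ge T$. Their difference $h$ solves
$$
h_{tt}+Lh=N(w_1)-N(w_2)-\gamma h_t .
$$
By (H1), the bound \eqref{flip} also holds for $N$. Hence, by Proposition \ref{wp}, the right side has norm at most $C(\rho^\nu+\gamma(T))\|\vec h(t)\|$ in $L^1([t,t+1];L^2)$ for $t\ge T$.

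The flow of $h_{tt}+Lh=0$ splits $\cH$ into two invariant subspaces. On the stable one, of dimension $\operatorname{rank}\Pi$, it decays like $e^{-kt}$. On the other it is bounded for negative times. Let $\Pi_{\rm st}$ be the projection onto the first. Use Duhamel's formula from $T$ on the first subspace, and from $+\infty$ on the second. For the finite number $Z=\sup_{t\ge T}e^{k(t-T)/4}\|\vec h(t)\|$, this gives
$$
Z\le C\|\Pi_{\rm st}\vec h(T)\|+C(\rho^\nu+\gamma(T))Z .
$$
Thus $\|\vec h(T)\|\le C\|\Pi_{\rm st}\vec h(T)\|$. So the values at time $T$ of these solutions lie on a Lipschitz graph over a subset of the stable subspace. The flow from $T$ back to $t_0$ is locally Lipschitz, and we conclude by taking the union over $T$.
\end{proof}

\subsection{The undamped equation}

In this subsection $\gamma\equiv0$. We begin with the one-pass theorem.

\begin{theorem}\label{onepass}
Let $Q$ and $Q_1$ be stationary states, possibly equal, with $Q$ nondegenerate. For every $\rho>0$ there is $\delta>0$ with the following property. If a radial solution on $[t_1,t_2]$ satisfies
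$$
\|\vec u(t_1)-\vec Q\|\le\delta\quad\mbox{and}\quad\|\vec u(t_2)-\vec Q_1\|\le\delta,
$$
then $\|\vec u(t)-\vec Q\|<\rho$ for all $t\in[t_1,t_2]$. In particular, no nonconstant radial solution converges in $\cH$ to $\vec Q$ as $t\to-\infty$ and to $\vec Q_1$ as $t\to+\infty$.
\end{theorem}

\begin{proof}
We may assume that $\rho\le\rho_Q$. Take counterexamples $u_n$ with $\delta=1/n$, and translate time so that the distance to $\vec Q$ first equals $\rho$ at $t=0$. By Proposition \ref{wp}, the initial times $-S_n$ tend to $-\infty$. By the same proposition, we can continue $u_n$ beyond its final time up to a time $T_n\to\infty$ such that still $\vec u_n(T_n)\to\vec Q_1$. Then (R1), (R3) and (R4) hold with $g_n=0$, and (R2) follows from Lemma \ref{apriori}(1). This contradicts Theorem \ref{rigid}.
\end{proof}

\begin{theorem}\label{seq}
Suppose that $|f'(y)|\le C|y|^{q}$ for $|y|\le1$, where $\beta_1:=q(d-1)/2>1$. Let $u$ be a global radial solution, let $u^L$ be a radial finite energy solution of $Pu^L=0$, and let $Q$ be nondegenerate. If
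$$
\|\vec u(t)-\vec u^L(t)-\vec Q\|\to0
$$
along one sequence $t=t_n\to\infty$, then the same holds as $t\to\infty$.
\end{theorem}

\begin{proof}
The function $U=u-u^L$ solves $PU=f(U)+g$, with $g=f(u)-f(U)$. By Lemma \ref{apriori} and \eqref{strauss}, there is $R_0$ such that $\|\vec U(t)\|_{>R_0}$ is bounded and
\begin{equation}\label{short}
\|f(u(t))\|_{L^2(|x|>R)}+\|g(t)\|_{L^2(|x|>R)}\le CR^{-\beta_1},\qquad R\ge R_0 .
\end{equation}
By dispersion and density, the following norms of $u^L$ tend to zero as $t\to\infty$: its local energy, its norm in $L^{2+\nu}\cap L^{p+1}$, and its norms in $Y_{1+\nu}([t,t+1])$ and $Y_p([t,t+1])$. With \eqref{short}, this shows that $\|g(t)\|_{L^2(|x|>R_0)}\to0$. With \eqref{flip}, it shows that $g\to0$ in $L^1L^2$ along any sequence of unit intervals tending to infinity on which $\vec u$ is uniformly bounded.

We next compute the limiting energy of $U$. Let $V=\chi_0U$, with $\chi_0$ as in Section 3. Then $\vec V$ is bounded in $\cH$, and $PV$ is bounded in $L^2$ and equals $f(u)$ for $|x|>R_1$. Let $\varphi$ be a free wave whose data have Fourier transforms in $C_c^\infty(\R^d\setminus\{0\})$. By non-stationary phase, there is $c>0$ such that $\|\varphi_t\|_{L^2(|x|<ct)}=O(t^{-2})$. Hence
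$$
\frac{d}{dt}\langle\vec V,\vec\varphi\rangle_{H^1\times L^2}=\langle PV,\varphi_t\rangle=O(t^{-2}+t^{-\beta_1}).
$$
So $\langle\vec V,\vec\varphi\rangle_{H^1\times L^2}$ has a limit, and evaluation along $t_n$ shows that the limit is zero. By density, $\langle\vec V,\vec u^L\rangle_{H^1\times L^2}\to0$. Since $U-V$ is supported in a fixed ball, we conclude that
$$
E(\vec U(\tau_n))\to E(\vec u)-\tfrac12\|\vec u^L\|^2
$$
whenever $\tau_n\to\infty$ and $\vec U(\tau_n)$ is bounded. Taking $\tau_n=t_n$ identifies this constant as $E(\vec Q)$.

Suppose that $\vec U(t)$ does not converge to $\vec Q$. Define $\rho$ and the exit times $t_n^*$ of $U$ as in the proof of Theorem \ref{main}. Then $t_n^*-t_n\to\infty$, by Proposition \ref{wp} with the source $g$. Choose $m(n)$ so large that $T_n=t_{m(n)}-t_n^*\ge n$. The functions $U(t_n^*+\cdot)$ satisfy (R1), (R2) and (R4). They satisfy (R3) by the decay of $g$, \eqref{short} and dominated convergence. This contradicts Theorem \ref{rigid}.
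\end{proof}

\subsection{Remarks and examples}

\noindent\textbf{Example (pure powers).} The nonlinearity \eqref{power} satisfies (H1) and (H2), with $\nu=\min\{1,p-1\}$ and $s=p+1$. For (H3) we use the following known fact. Let $d\ge3$ and let $Q\ne0$ be a stationary state. Then the solution of
$$
\varphi''+\frac{d-1}{r}\varphi'-\varphi+p|Q|^{p-1}\varphi=0,\qquad\varphi(0)=1,\quad\varphi'(0)=0,
$$
is unbounded as $r\to\infty$. For the ground state this is due to Kwong \cite{KW}. For sign-changing states it is established by Tang in the course of his uniqueness proof \cite[Sections 3--5]{TANG}. An element of $\ker L$ would be a bounded multiple of $\varphi$, so $Q$ is nondegenerate. The state $Q=0$ is clearly nondegenerate.

Under (H3) the stationary states are isolated, hence countable. Theorems \ref{main} and \ref{rate} therefore give the following.

\begin{corollary}\label{cor}
Let $3\le d\le6$, and assume \eqref{power} and \eqref{gamma}. Then every radial solution of \eqref{eq} either blows up in finite time or converges in $H^1\times L^2$ to a stationary state $Q$. Every global solution is slow, except for initial data in a countable union of sets of finite Hausdorff dimension. In particular, if $\gamma=\alpha/t$ with any $\alpha>0$, then for all other global solutions
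$$
\lim_{t\to\infty}t^{\alpha}\big(E(t)-E(\vec Q)\big)\in(0,\infty).
$$
\end{corollary}

For the same $d$ and $p$, Theorem \ref{onepass} applies to all stationary states. So does Theorem \ref{seq} when $p>1+\frac2{d-1}$.

\medskip
\noindent\textbf{Sharpness.} Suppose that $\gamma\ge0$ is bounded and integrable. Small nonzero data give global solutions that stay small, with $E(t)$ comparable to $\|\vec u(t)\|^2$. Then $E'\ge-C\gamma E$, so $E(t)$ has a positive limit. Since $0$ is the only small stationary state, these solutions converge to no stationary state. Thus the condition $\Gamma(t)\to\infty$ in Theorem \ref{main} cannot be weakened.

\medskip
\noindent\textbf{Limitations.} Nondegeneracy provides the exponential departure in Lemma \ref{past}. We do not treat degenerate states, which \cite{BRS2} allows when $a<1/3$, nor solutions without radial symmetry. For $\gamma\equiv0$ we do not prove the existence of the sequence required in Theorem \ref{seq}, so the undamped conjecture remains open.

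\section{Proofs of auxiliary lemmas}

We first need an estimate for the linear equation. It says that a wave which lies to the left of a moving plane at two times also does so in between, up to a Gaussian error. Let $[\vec v]_R$ and $[G]_R$ denote the $H^1\times L^2$ norm and the $L^2$ norm over the half-space $\{x_1>R\}$.

\begin{lemma}\label{three}
There is $C_*\ge1$, depending only on $d$, with the following property. Let $v$ be a finite energy solution of $Pv=G\in L^1([0,\ell];L^2)$. Let $X:\R\to\R$ be affine and let $0<\Lambda\le\ell$. Then, for $0\le t\le\ell$,
\begin{align*}
[\vec v(t)]_{X(t)+\Lambda}\le{}&C_*\Big([\vec v(0)]_{X(0)}+[\vec v(\ell)]_{X(\ell)}+\int_0^\ell[G(\tau)]_{X(\tau)}\,d\tau\Big)\\
&+C_*e^{-\Lambda^2/(C_*\ell)}\Big(\|\vec v(0)\|+\|\vec v(\ell)\|+\int_0^\ell\|G(\tau)\|_2\,d\tau\Big).
\end{align*}
\end{lemma}

\begin{proof}
Operator norms are taken on $H^1\times L^2$, and $\langle\xi\rangle=(1+\xi\cdot\xi)^{1/2}$. The free group is
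$$
S(\tau)=\sum_\pm e^{\mp i\tau\langle D\rangle}\pi_\pm(D),\qquad
\pi_\pm(\xi)=\frac12\begin{pmatrix}1&\pm i\langle\xi\rangle^{-1}\\ \mp i\langle\xi\rangle&1\end{pmatrix}.
$$
Conjugation by $e^{\kappa x_1}$ replaces $\xi$ by $\xi+i\kappa e_1$ in a multiplier that is holomorphic and bounded in the corresponding strip. For $0\le\kappa\le1/2$, the operators $\pi_\pm(D+i\kappa e_1)$ are uniformly bounded. By Taylor's formula,
$$
\big|e^{\mp i\tau\langle\xi+i\kappa e_1\rangle}\big|\le e^{\tau\kappa V_\pm(\xi)+C|\tau|\kappa^2},\qquad V_\pm(\xi)=\pm\xi_1/\langle\xi\rangle .
$$
The group velocities $V_\pm$ are $1$-Lipschitz in $\xi_1$.

Let $X'$ be the slope of $X$, and let $A_\pm=\{\xi:V_\pm(\xi)\le X'\}$. Let $\chi_\pm$ be the convolution in $\xi_1$ of the indicator of $A_\pm$ with $\mathcal G(\eta)=(\ell/\pi)^{1/2}e^{-\ell\eta^2}$. It is entire in $\xi_1$. If $\xi-\eta e_1\in A_\pm$, then $V_\pm(\xi)-X'\le|\eta|$. Hence, for $0\le\tau\le\ell$,
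$$
|\chi_\pm(\xi+i\kappa e_1)|\,e^{\tau\kappa(V_\pm(\xi)-X')}\le e^{\ell\kappa^2}\int\mathcal G(\eta)e^{\ell\kappa|\eta|}\,d\eta\le2e^{2\ell\kappa^2}.
$$
The same bound holds for $1-\chi_\pm$ and $-\ell\le\tau\le0$, by using the complement of $A_\pm$.

Put $B=\sum_\pm\chi_\pm(D)\pi_\pm(D)$. Let $\mathcal K(\tau)$ stand for $S(\tau)B$ when $0\le\tau\le\ell$, and for $S(\tau)(1-B)$ when $-\ell\le\tau\le0$. We have shown that, for some $C_1\ge1$,
\begin{equation}\label{weight}
\big\|e^{\kappa x_1}\mathcal K(\tau)e^{-\kappa x_1}\big\|\le Ce^{\kappa X'\tau+C_1\ell\kappa^2},\qquad0\le\kappa\le\tfrac12 .
\end{equation}
Duhamel's formula, used from both ends of the interval, gives
\begin{align*}
\vec v(t)={}&S(t)B\vec v(0)+\int_0^tS(t-\tau)B\,(0,G(\tau))\,d\tau\\
&+S(t-\ell)(1-B)\vec v(\ell)-\int_t^\ell S(t-\tau)(1-B)(0,G(\tau))\,d\tau .
\end{align*}
Each term is built from expressions $\mathcal K(t-\tau)h$. With a smooth cutoff, write $h=h_1+h_2$, where $h_1$ is supported in $x_1\ge X(\tau)$ and $h_2$ in $x_1\le X(\tau)+1$. For $h_1$, use \eqref{weight} with $\kappa=0$. For $h_2$, \eqref{weight} gives
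$$
[\mathcal K(t-\tau)h_2]_{X(t)+\Lambda}\le Ce^{-\kappa\Lambda+C_1\ell\kappa^2}\|h\| .
$$
The choice $\kappa=\Lambda/(2C_1\ell)$ completes the proof.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{expo}.}
For $t\le0$ the claim follows from \eqref{V3} and \eqref{strauss}. Put $c=b/2$. For $t\ge0$ and $y>0$, define
$$
\cN(t,y)=[\vec v(t)]_{ct+y},\qquad\Psi(t,y)=\frac{y^2}{t+y},\qquad\psi_j=\min\{\kappa\Psi,j\},
$$
where $\kappa>0$ will be small. Since $v$ is radial, the one-dimensional Sobolev inequality in the unit ball centered at $|x|e_1$ gives
\begin{equation}\label{half}
|v(t,x)|\le C[\vec v(t)]_R\qquad\mbox{for }|x|\ge R+1,\ R\ge1 .
\end{equation}

Fix $\theta\in(1/2,1)$ with $q:=(1+\nu)\theta^2>1$. Put $A=\max\{1,3/(q-1)\}$ and $K=\max\{20,6C_*\}$. By \eqref{V4}, there is $C_0$ such that
\begin{equation}\label{start}
\cN(t,y)\le C_0(t+y)^{-1}(3+t+y)^{-A}.
\end{equation}
We claim that, if $\kappa$ is small enough, then for every integer $j\ge0$
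\begin{equation}\label{ind}
\cN(t,y)\le C_0(t+y)^{-1}e^{-\psi_j(t,y)}\qquad\mbox{for all }t\ge0,\ y>0 .
\end{equation}
The constants below do not depend on $j$ or $\kappa$.

The case $j=0$ follows from \eqref{start}. Assume \eqref{ind} for some $j$. Since $\psi_{j+1}\le\psi_j+1$, we have
\begin{equation}\label{weak}
\cN(\tau,\eta)\le3C_0(\tau+\eta)^{-1}e^{-\psi_{j+1}(\tau,\eta)}\qquad\mbox{for all }\tau\ge0,\ \eta>0 .
\end{equation}
Fix $(t,y)$, and write $r=t+y$ and $\psi=\psi_{j+1}(t,y)$. If $\psi\le A\ln(3+r)$, the desired bound follows from \eqref{start}. So assume that $\psi>A\ln(3+r)$. Then
\begin{equation}\label{large}
r\ge y\ge\Psi(t,y)\ge\psi/\kappa\ge1/\kappa .
\end{equation}

Put
$$
\ell=Kr,\qquad\eta(\tau)=\theta y\,\frac{r+\tau}{r+t}\ge\frac y4\quad(0\le\tau\le\ell).
$$
The line $\tau\mapsto(\tau,\eta(\tau)/\theta)$ passes through $(t,y)$, and the derivative of $\Psi$ along it vanishes at that point. Since $\Psi$ is convex, $\Psi\ge\Psi(t,y)$ on this line. Therefore
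$$
\Psi(\tau,\eta(\tau))\ge\theta^2\Psi(t,y).
$$
Moreover $\eta(\ell)\ge Ky/4$, so $\Psi(\ell,\eta(\ell))\ge\frac K{20}\Psi(t,y)\ge\Psi(t,y)$. By \eqref{weak},
\begin{equation}\label{along}
\cN(\tau,\eta(\tau))\le Ce^{-\theta^2\psi},\qquad\cN(\ell,\eta(\ell))\le\frac{3C_0}{Kr}e^{-\psi}.
\end{equation}

We apply Lemma \ref{three} with $X(\tau)=c\tau+\eta(\tau)+1$ and $\Lambda=(1-\theta)y-1$, so that $X(t)+\Lambda=ct+y$. For small $\kappa$, \eqref{large} ensures that $y/4>R_1$ and $\Lambda\ge(1-\theta)y/2$. From \eqref{V2}, \eqref{V3}, \eqref{half} and \eqref{along}, we get
$$
[\vec v(0)]_{X(0)}\le Ce^{-\lambda y/4},\qquad[G(\tau)]_{X(\tau)}\le C\big(e^{-\varepsilon_0y/4}+e^{-q\psi}\big).
$$
By \eqref{V1}, the Gaussian error in Lemma \ref{three} is at most
$$
C\ell\exp\Big(-\frac{(1-\theta)^2}{4C_*K}\Psi(t,y)\Big).
$$
By \eqref{large}, each of these exponentials is at most $e^{-q\psi}$ when $\kappa$ is small. Since $e^{-(q-1)\psi}\le r^{-3}$ and $r^{-1}\le\kappa$, we obtain
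$$
\cN(t,y)\le\frac{3C_*C_0}{Kr}e^{-\psi}+Cre^{-q\psi}\le\Big(\frac{C_0}2+C\kappa\Big)r^{-1}e^{-\psi}.
$$
For small $\kappa$, this is \eqref{ind} for $j+1$.

Letting $j\to\infty$, we get $\cN(t,y)\le C_0e^{-\kappa\Psi(t,y)}$ for $y\ge1$. If $|x|\ge bt+2$, take $y=|x|-ct-1$. Then $y\ge|x|/2\ge ct$, so $\Psi(t,y)\ge cy/2$. Thus \eqref{half} gives $|v(t,x)|\le Ce^{-\kappa c|x|/4}$. For $|x|<bt+2$ the claim follows from the boundedness of $v$. \qed

\bigskip
\noindent\textbf{Proof of Lemma \ref{super}.}
Fix $b\in(0,1)$, take $\varepsilon_1$ from Lemma \ref{expo}, and put $\varepsilon_2=\frac12\min\{\varepsilon_0,\nu\varepsilon_1,\lambda\}$. By \eqref{V2},
\begin{equation}\label{pot}
|G|\le C\min\big\{1,e^{-\varepsilon_2(|x|-bt_+)}\big\}|v|\qquad\mbox{for }|x|>R_1 .
\end{equation}
For $r>0$, consider the open convex set
$$
D_r=\{(\sigma,\kappa):\ 0<\kappa<r,\ \ b\kappa<\sigma<\lambda\}.
$$
Call a function $h$ \emph{$r$-admissible} if $e^{\kappa|x|-\sigma t}h\in L^2(\R^{1+d})$ for all $(\sigma,\kappa)\in D_r$. As $D_r$ is open, these weighted functions then also belong to $L^1$. By \eqref{V3} and Lemma \ref{expo}, $v$ is $2\varepsilon_2$-admissible.

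We show that if $v$ is $r$-admissible with $r\ge2\varepsilon_2$, then $v$ is $r'$-admissible, where $r'=r+\varepsilon_2$. By iteration, this proves the lemma whenever $b\kappa<\sigma<\lambda$. That suffices, since $b$ is arbitrarily small.

\medskip
\noindent\emph{Step 1: $G$ is $r'$-admissible.} Let $(\sigma,\kappa)\in D_{r'}$. The region $|x|\le R_1$ is handled by \eqref{V1}. For $|x|>R_1$ and $\kappa\le\varepsilon_2$, use $|G|\le C|v|$. For $|x|>R_1$ and $\kappa>\varepsilon_2$, use \eqref{pot}, together with $(\sigma,\kappa-\varepsilon_2)\in D_r$ when $t\le0$, and $(\sigma-b\varepsilon_2,\kappa-\varepsilon_2)\in D_r$ when $t\ge0$.

\medskip
\noindent\emph{Step 2: the transform of $G$ vanishes on the characteristic variety.} Write $x=(x_1,x')$. Fix $\xi'\in\R^{d-1}$ and let $m=(1+|\xi'|^2)^{1/2}$. Let $\hat v(t,x_1)$ and $\hat G(t,x_1)$ be the Fourier transforms in $x'$ at the frequency $\xi'$. Set
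$$
\tilde v(\omega,\zeta)=\iint e^{-\omega t+\zeta x_1}\hat v\,dx_1dt,
$$
and define $\tilde G$ in the same way. Let $\mathcal T_r=\{(\omega,\zeta)\in\mathbb C^2:(\operatorname{Re}\omega,\operatorname{Re}\zeta)\in D_r\}$. Then $\tilde v$ is holomorphic on $\mathcal T_r$, $\tilde G$ is holomorphic on $\mathcal T_{r'}$, and
$$
\mathcal P\tilde v=\tilde G\quad\mbox{on }\mathcal T_r,\qquad\mbox{where }\ \mathcal P=\omega^2-\zeta^2+m^2 .
$$
Every zero of $\mathcal P$ in $\mathcal T_{r'}$ has the form $m(\sinh\vartheta,\cosh\vartheta)$, with $\vartheta=\vartheta_1+i\vartheta_2$ and $|\vartheta_2|<\pi/2$. Its real part is
$$
m\cos\vartheta_2\,(\sinh\vartheta_1,\cosh\vartheta_1).
$$
As $|\vartheta_2|$ increases to $\pi/2$, this point moves along a ray towards the origin. It stays in $D_{r'}$ and eventually enters $D_r$. So the holomorphic function $\vartheta\mapsto\tilde G(m\sinh\vartheta,m\cosh\vartheta)$ vanishes on an open subset of each component of its domain, and hence vanishes identically. The gradient of $\mathcal P$ is nonzero on its zero set. Therefore $\tilde V:=\tilde G/\mathcal P$ is holomorphic on $\mathcal T_{r'}$, and it extends $\tilde v$.

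\medskip
\noindent\emph{Step 3: division.} Since $\mathcal P$ is monic of degree two in $\omega$, Malgrange's inequality gives, for small $\delta>0$,
$$
\delta^2|\tilde V(\omega,\zeta)|\le\frac1{2\pi}\int_0^{2\pi}|\tilde G(\omega+\delta e^{i\varphi},\zeta)|\,d\varphi .
$$
To see this, write $\mathcal P(\omega+z,\zeta)=(z-z_1)(z-z_2)$. The polynomial $\prod_{j}(\delta-\bar z_jz/\delta)$ has the same modulus on $|z|=\delta$, and it equals $\delta^2$ at $z=0$. Now apply the mean value property to its product with $\tilde V(\omega+z,\zeta)$.

By Step 1 and Plancherel's theorem, the $L^2$ norms of $\tilde V$ on the planes with fixed real part are therefore locally bounded on $D_{r'}$. By the Paley--Wiener theorem for tubes \cite[Chapter III, Theorem 2.3]{SW}, a holomorphic function with this property is the Laplace transform of a single function lying in the corresponding weighted $L^2$ spaces. Since $\tilde V=\tilde v$ on $\mathcal T_r$, that function is $\hat v$. Thus, for $(\sigma,\kappa)\in D_{r'}$ and small $\delta$ independent of $\xi'$,
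$$
\|e^{\kappa x_1-\sigma t}\hat v\|_{L^2(\R^2)}\le\delta^{-2}\|e^{\kappa x_1-\sigma t+\delta|t|}\hat G\|_{L^2(\R^2)} .
$$
Squaring and integrating in $\xi'$, we get $e^{\kappa x_1-\sigma t}v\in L^2(\R^{1+d})$ for all $(\sigma,\kappa)\in D_{r'}$.

Since $v$ is radial, $x_1$ may be replaced by $x\cdot\mathbf n$ for any unit vector $\mathbf n$. For $\kappa<\kappa'$, the weight $e^{\kappa|x|}$ is bounded by a finite sum of weights $e^{\kappa'x\cdot\mathbf n}$. As $D_{r'}$ is open, $v$ is $r'$-admissible. \qed

\end{document}
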